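\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calL}{\mathcal L}
\newcommand{\ii}{\mathrm i}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Oscillator representations versus affine opers]{Oscillator representations versus affine opers. \\ The ODE/IM correspondence for arbitrary higher ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
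We diagonalize the $Q$-operators of the quantum $\widehat{\mathfrak{sl}}_{l+1}$-KdV model, defined as traces over $q$-oscillator and prefundamental representations, for every $l \ge 2$ and at every level. For generic parameters in the domain where the defining integrals converge, the eigenvectors of level $N$ are in bijection with the affine opers having $N$ apparent singularities, and the eigenvalues are the spectral determinants of these opers. This proves the ODE/IM conjecture of Feigin and Frenkel for these models and parameters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the quantum group approach to integrable systems, integrals of motion are traces over representations of a Borel subalgebra of a quantum loop algebra. The most elementary of them are the $Q$-operators. They come from the $q$-oscillator representations, which were introduced in order to find the spectrum of the quantum KdV model \cite{BLZ97, BLZ99} and of its analogues with $W$-symmetry \cite{BHK, Koj}. For $\mathfrak{sl}_{l+1}$ of any rank, Boos, G\"ohmann, Kl\"umper, Nirov and Razumov \cite{BGKNR} computed the $\ell$-weights of these representations and related them to the prefundamental representations of \cite{HJ}. Such results give functional relations between the $Q$-operators. They do not say which solutions of the relations are eigenvalues.

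The conjectural answer is the ODE/IM correspondence. For $l = 1$, Dorey and Tateo \cite{DT} and Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ01} identified the vacuum eigenvalues with spectral determinants of Schr\"odinger operators. Potentials for the excited states were proposed in \cite{BLZ03}. They were studied at large momentum in \cite{CM21, CM23} and at the free fermion point in \cite{MRu}. For the vacuum at higher ranks see \cite{DDT, BHK}. Feigin and Frenkel \cite{FF} conjectured that in any rank the states correspond to affine opers. In the precise form given by Masoero and Raimondo \cite[Conjecture 0.1]{MR}, each state of level $N$ should have the same $Q$-functions as a unique oper with $N$ additional singularities of trivial monodromy. Both sides are known to satisfy the same functional relations \cite{MRV, FH18, MR}. As is explained in \cite{MR}, what was missing is a bijection between states and opers which matches the $Q$-functions.

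We construct this bijection for $\mathfrak{sl}_{l+1}$ with arbitrary $l \ge 2$, see Theorem \ref{t:main}. No analytic or asymptotic property of the eigenvalues is assumed. We compute the eigenvalues and the spectral determinants separately and find the same explicit series. It depends on a solution of the Bethe equations proposed by Litvinov \cite{Lit} for the local integrals of motion. We therefore also obtain an explicit map between these Bethe roots and the singular points of the opers. The problem of finding such a map was raised in \cite{LV, PW}.

Several ideas come from earlier work. Jack polynomials were applied to the vacuum Coulomb gas integrals for $l = 1$ by Fendley, Lesage and Saleur \cite{FLS}. Our Bethe covectors follow the idea of Feigin, Jimbo, Miwa and Mukhin \cite{FJMM15} that evaluation at Bethe roots is a twisted trace. Related eigenvectors and eigenvalue formulas, in the setting of the $R$-matrices of \cite{MO} and their toroidal versions, appear in \cite{FJMM17, AO, LV}. The passage to differential operators uses the rational Baker functions of Segal and Wilson \cite{SW, Wil}, in the spirit of the bispectral duality of \cite{MTV}.

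Section \ref{s:def} contains the definitions and the theorem. In section \ref{s:jack} we turn the trace over $l$ oscillators into a trace over Jack polynomials, and in section \ref{s:bethe} we find its eigenvalues. In section \ref{s:oper} we relate the Bethe equations to opers and compute the spectral determinants. In section \ref{s:count} we count the opers and describe their singular points. The proof is completed in section \ref{s:proof}, and the results are summarized in the last section.

Throughout the paper
\[
l \ge 2, \qquad r = l + 1, \qquad 0 < g < 1 - 1/r, \qquad q = e^{\ii \pi g}, \qquad \kappa_q = q - q^{-1}.
\]
The momenta $p_j \in \bbC$ are indexed by $j = 1, \ldots, r$, understood modulo $r$. We write
\[
P(x) = \prod_{j=1}^r (x - p_j), \qquad \omega_j = e^{2 \pi \ii p_j}.
\]
We assume that the parameters are \emph{generic}, which means that $g, p_1, \ldots, p_r$ are algebraically independent over $\bbQ$.

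\section{\texorpdfstring{$Q$}{Q}-operators and opers} \label{s:def}

\subsection{\texorpdfstring{$Q$}{Q}-operators}

We use the conventions of \cite{BGKNR} for the Borel subalgebra $\mathrm U_q(\mathfrak b_+)$, its generators $e_0, \ldots, e_l$ and the simple roots $\alpha_0, \ldots, \alpha_l$. The representation $\chi^+$ of the $q$-oscillator algebra is given by $N v_m = m v_m$, $b^\dagger v_m = v_{m+1}$ and $b v_m = [m]_q v_{m-1}$, $m \ge 0$. The representation $\theta_r$ acts on $l$ copies of $\chi^+$ by
\begin{equation} \label{rho}
e_0 \mapsto b_1^\dagger q^{N_2 + \cdots + N_l}, \qquad e_i \mapsto - b_i b_{i+1}^\dagger q^{N_i - N_{i+1} - 1}, \qquad e_l \mapsto - \kappa_q^{-1} b_l q^{N_l},
\end{equation}
where $0 < i < l$. The representation $\theta_a$, $a = 1, \ldots, r$, is obtained by the rotation $e_i \to e_{i-a}$ and by replacing some of the $\chi^+$ with the representation $\chi^-$, where $N$ takes negative values. This replacement only changes the sign of all traces, regarded as rational functions of the twist, so it does not affect normalized traces. In $(\theta_a)_\zeta$ a word containing each $e_i$ exactly $n$ times acquires the factor $\zeta^{ns}$. Let $\mathsf h$ be the Cartan element with $\langle \alpha_i, \mathsf h \rangle = p_i - p_{i+1}$. In $\theta_r$ it acts as $\sum_j (p_r - p_j) N_j$.

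Let $\widehat\calF$ be the Fock space of $r$ bosons with vacuum $\ket 0$, where
\[
\Phi_j(t) = \sum_{k \ne 0} \gamma_{j,k} \frac{t^k}{k}, \qquad [\gamma_{j,k}, \gamma_{j',k'}] = g k \, \delta_{j j'} \delta_{k+k',0}, \qquad \gamma_{j,k} \ket 0 = 0, \quad k > 0.
\]
The quantum space $\calF$ is the subspace generated by the modes of the differences $\Phi_j - \Phi_{j+1}$. Both spaces are graded by the level, and
\[
\sum_{N \ge 0} \dim \calF_N \, y^N = \prod_{k \ge 1} (1 - y^k)^{-l}.
\]
For a word $\mathbf i = (i_1, \ldots, i_k)$ containing all the letters $0, \ldots, l$ equally often, the ordered product of the corresponding vertex operators is
\[
V_{\mathbf i}(u) = \prod_{m < n} \Bigl( 2 \sin \frac{u_m - u_n}{2} \Bigr)^{g (\alpha_{i_m} | \alpha_{i_n})} \, {:} \prod_m e^{\ii (p_{i_m + 1} - p_{i_m}) u_m + (\Phi_{i_m} - \Phi_{i_m + 1})(e^{-\ii u_m})} {:}.
\]
Following \cite{BLZ97, BHK, Koj}, the normalized transfer operator of a module $W$ is
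\begin{equation} \label{T}
T_W = \sum_{\mathbf i} \frac{\Tr_W (e^{2 \pi \ii \mathsf h} e_{i_1} \cdots e_{i_k})}{\Tr_W e^{2 \pi \ii \mathsf h}} \int_{2\pi > u_1 > \cdots > u_k > 0} V_{\mathbf i}(u) \, du.
\end{equation}
The normalized traces are power series in the $\omega_{i+1} / \omega_i$, which are summed to rational functions. We define
\[
Q_a(\lambda) = T_{(\theta_a)_\zeta}, \qquad \lambda = q^{1 - r/2} \bigl( - \ii \Gamma(1 - g) \bigr)^r \zeta^s.
\]
To begin with, these are formal power series in $\lambda$.

\subsection{Opers and spectral determinants}

Let $D = z \, d/dz$. By an \emph{oper} we mean an operator
\begin{equation} \label{L}
L = P(D) - z + \sum_{j=0}^{r-2} u_j(z) D^j
\end{equation}
with the following properties. The $u_j$ are rational, vanish at $0$ and are finite at $\infty$. For every $\lambda$, all solutions of
\begin{equation} \label{ode}
L \Psi = \lambda z^g \Psi
\end{equation}
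are meromorphic near each point of $\bbC^\times$. This is the scalar form of the opers of \cite{FF, MR}. In \cite{MR} the singular points in $\bbC^\times$ are in addition required to be of highest coroot type, that is, to have the exponents
\begin{equation} \label{exp}
-1, \ 1, \ 2, \ \ldots, \ r - 2, \ r.
\end{equation}
We do not impose this condition.

Equation \eqref{ode} has a unique solution $\Psi_a(z, \lambda)$ equal to $z^{p_a}$ times a power series in $z$ and $\lambda z^g$ with constant term $1$. The spectral determinants of $L$ are
\begin{equation} \label{A}
A_a(\lambda) = \lim_{z \to +\infty} \frac{\Psi_a(z, \lambda)}{\Psi_a(z, 0)}, \qquad
A_I(\lambda) = \frac{\det \bigl( \omega_a^{-n} A_a(q^{k - 1 - 2n} \lambda) \bigr)}{\det ( \omega_a^{-n} )}.
\end{equation}
Here $I \subset \{1, \ldots, r\}$ has $k$ elements, and in the determinants $a \in I$ and $0 \le n < k$. The existence of the limit is proved below. The $A_a$ are the normalized Frobenius coefficients of the subdominant solution of the adjoint equation. Since $\Psi_a(e^{2\pi\ii} z, \lambda) = \omega_a \Psi_a(z, q^2 \lambda)$, the $A_I$ are those of the exterior product of $k$ rotated subdominant solutions. These are the $Q$-functions of \cite{DDT, MRV, MR}.

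\begin{theorem} \label{t:main}
Let $l \ge 2$ and $0 < g < l/(l+1)$, and let the parameters be generic.
\begin{enumerate}
\item Every singular point of an oper in $\bbC^\times$ has the exponents \eqref{exp}. There are exactly $\dim \calF_N$ opers with $N$ such points.
\item The space $\calF_N$ has a basis $v_L$, indexed by these opers, such that
\[
Q_a(\lambda) \, v_L = A_a(\lambda) \, v_L, \qquad a = 1, \ldots, r.
\]
The transfer operator of the prefundamental representation $L^+_{i, \, q \zeta^s}$, $i = 1, \ldots, l$, acts on $v_L$ by $A_{\{i+1, \ldots, r\}}(\lambda)$.
\item For almost all parameters and each $a$, different opers have different functions $A_a$. Hence the oper corresponding to an eigenvector is unique.
\end{enumerate}
\end{theorem}

\section{Oscillator traces and Jack polynomials} \label{s:jack}

\subsection{Preliminaries}

Fix $a$ and $n \ge 1$. Let $M$ be the Hilbert space of symmetric functions of $t_j = e^{-\ii \tau_j}$, $j = 1, \ldots, n$, with the measure
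\[
d\mu = \frac{|\Delta(t)|^{2g}}{n! \, (2\pi)^n} \, d\tau, \qquad \Delta(t) = \prod_{i<j} (t_i - t_j).
\]
We recall some facts from \cite[VI.6, VI.10]{Mac}. The Jack polynomials $\ket m$ with parameter $1/g$, where $m_1 \ge \cdots \ge m_n$ are integers, form an orthogonal basis of $M$. We normalize them to equal $1$ at $(1, \ldots, 1)$. Multiplication by $t_1 \cdots t_n$ adds $1$ to each $m_i$. Put
\[
x_i = p_a + m_i + g(n - i),
\]
and let $\pi_k$ be multiplication by $\sum_i t_i^k$. The Pieri rule is
\begin{equation} \label{pieri}
\pi_{\pm 1} \ket m = \sum_i c_i^\pm(x) \ket{m \pm \epsilon_i}, \qquad c_i^\pm(x) = \prod_{j \ne i} \frac{x_i - x_j \pm g}{x_i - x_j},
\end{equation}
where the $\epsilon_i$ are the unit vectors. Define diagonal operators by
\[
H \ket m = \frac12 \sum_i x_i (x_i + 1) \ket m, \qquad K(p) \ket m = \prod_i \frac{\Gamma(x_i - p + g)}{\Gamma(x_i - p + 1)} \ket m.
\]
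The Cauchy identity and the norm formula say that for $|s_i| < 1$
\begin{equation} \label{cauchy}
(K(p_a) f)(s) = \Gamma(g)^n \int \Pi(s, t) f(t) \, d\mu(t), \qquad \Pi(s, t) = \prod_{i,j} (1 - s_i / t_j)^{-g}.
\end{equation}
For a Laurent polynomial $f$ this remains true at the points of the torus with distinct $s_i$, since $g < 1$.

We say that the passage from $m$ to $m + \epsilon_i$ adds a box of \emph{content} $c = x_i + 1$. It adds $c$ to the eigenvalue of $H$ and multiplies that of $K(p)$ by $\psi(c - p)$, where
\[
\psi(u) = (u + g - 1)/u.
\]
After conjugation by $|\Delta|^g$, the operator $H$ is the Sutherland operator. It equals $\frac12 \sum_i (t_i \partial_i + c_0)^2$ plus a potential, where $c_0 = p_a + (g(n-1) + 1)/2$. In this gauge
\begin{equation} \label{ell}
\ell_k := \frac1k [H, \pi_k] = \sum_i t_i^k \Bigl( t_i \partial_i + c_0 + \frac k2 \Bigr), \qquad [\ell_k, \pi_j] = j \, \pi_{k+j}.
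\end{equation}
It follows that $\pi_k$ only adds boxes for $k > 0$ and only removes boxes for $k < 0$. We write $\mathsf A_k = \ad \pi_k$.

\begin{lemma} \label{l:ward}
For $k \ne 0$ the operator $K = K(p)$ satisfies
\begin{equation} \label{ward}
[\ell_k, K] = \frac g2 \sgn k \sum_{\substack{i + j = k \\ ij > 0}} \mathsf A_i \mathsf A_j K + \Bigl( p + \frac{1-g}{2} \Bigr) \mathsf A_k K + \frac{(1-g)k}{2} (\pi_k K + K \pi_k).
\end{equation}
\end{lemma}

\begin{proof}
Each matrix element, divided by an eigenvalue of $K$, is rational in $p$. So we may assume that $\nu = p_a - p$ is a positive integer. By \eqref{cauchy}, in the gauge of \eqref{ell} the kernel of $K$ is locally a constant multiple of
\[
C \cdot \prod_i (t_i / s_i)^{\nu + ng/2}, \qquad C = \prod_{i<j} \bigl( (y_i/y_j)^{1/2} - (y_j/y_i)^{1/2} \bigr)^{g \varepsilon_i \varepsilon_j}.
\]
Here $y = (s, t)$, and $\varepsilon_i$ equals $1$ for the variables $s$ and $-1$ for the variables $t$. After integration by parts, $\ad \ell_k$ acts on a kernel as $\sum_i y_i^k (y_i \partial_i + \varepsilon_i c_0 + k/2)$. The operator $\mathsf A_k$ acts as $\sum_i \varepsilon_i y_i^k$. Since $\sum_i \varepsilon_i = 0$, we have
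\[
\sum_i y_i^{k+1} \partial_i \log C = \frac g2 \sum_{i<j} \varepsilon_i \varepsilon_j (y_i^k - y_j^k) \frac{y_i + y_j}{y_i - y_j} = \frac g2 \Bigl( \sgn k \sum_{\substack{i + j = k \\ ij > 0}} \mathsf A_i \mathsf A_j - k \sum_i y_i^k \Bigr).
\]
It remains to note that $c_0 - \nu - ng/2 = p + (1-g)/2$.
\end{proof}

\subsection{One oscillator}

Let $s_i = e^{-\ii \sigma_i}$ and $t_j = e^{-\ii \tau_j}$, with all angles in $(0, 2\pi)$. Put
\[
h_i = \#\{j \mid \tau_j < \sigma_i\} - \#\{j \mid \sigma_j < \sigma_i\}, \qquad \delta = \sum_i (\sigma_i - \tau_i).
\]
For $|u| < 2\pi$ the argument of $1 - e^{\ii u}$ is $(u - \pi \sgn u)/2$. This gives
\begin{equation} \label{phase}
\Pi = |\Pi| \, e^{\ii g n \delta / 2} \, q^{n/2 - \sum_i h_i}.
\end{equation}
The Cauchy determinant gives
\begin{equation} \label{bound}
|\Delta(s) \Delta(t)|^g \, |\Pi| \le \sum_{\varsigma \in S_n} \prod_i |s_i - t_{\varsigma(i)}|^{-g}.
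\end{equation}
Hence $\Pi$ times any bounded symmetric function is the kernel of a bounded operator on $M$.

\begin{lemma} \label{l:kernel}
Let $\omega = e^{2\pi\ii\nu}$. The operator $\Gamma(g)^{-n} K(p_a - \nu)$ has the kernel
\begin{equation} \label{kernel}
\Pi(s, t) \, e^{\ii \nu \delta} (1 - \omega) \sum_{m \ge 0} \omega^m \prod_i \bigl( 1 - q^{2(m + h_i)} \bigr),
\end{equation}
where the sum is continued as a rational function of $\omega$.
\end{lemma}

\begin{proof}
The sum equals
\[
\sum_{S \subset \{1, \ldots, n\}} (-1)^{|S|} \frac{q^{2 \sum_{i \in S} h_i}}{1 - \omega q^{2|S|}}.
\]
For integer $\nu$ only $S = \varnothing$ contributes to \eqref{kernel}, and the statement follows from \eqref{cauchy}. Let $F(\nu)$ be a matrix element of \eqref{kernel} between two Jack polynomials. It is meromorphic in $\nu$. The matrix elements of $K(p_a - \nu)$ are holomorphic and bounded in a right half-plane. By Carlson's theorem it suffices to prove the same for $F$.

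We have $2\pi m + \delta = \int_0^{2\pi} \mathsf N(u) \, du$, where $\mathsf N(u) = m + \#\{\tau_j < u\} - \#\{\sigma_j < u\}$. The product in \eqref{kernel} vanishes if $\mathsf N$ steps from $0$ to $-1$. So only terms with $\mathsf N \ge 0$ contribute, and $F$ is bounded for $\operatorname{Im} \nu \ge 1$. For $\operatorname{Im} \nu \le -1$ we replace the sum by minus the sum over $m < 0$. Now only terms with $\mathsf N \le -1$ contribute, which compensates the growth of $1 - \omega$. In the remaining strip $F$ is bounded away from the possible poles $\nu + gk \in \bbZ$, $1 \le k \le n$. By the maximum principle, it remains to show that these poles are absent for large $\operatorname{Re} \nu$.

The residue is a sum over the subsets $S$ with $k$ elements. Comparing arguments as in \eqref{phase}, we find that $|\Delta(s)|^{2g} \, \Pi \, e^{\ii \nu \delta} q^{2 \sum_{i \in S} h_i}$ is a constant multiple of
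\begin{multline*}
|\Delta(s_S) \Delta(s_{S^c})|^{2g} \prod_i (t_i / s_i)^{\nu + gk} \prod_{i \in S, \, j \notin S} (1 - s_j / s_i)^{2g} \\
\times \prod_{i \in S} \prod_j (1 - t_j / s_i)^{-g} \prod_{i \notin S} \prod_j (1 - s_i / t_j)^{-g}.
\end{multline*}
Multiply all $s_i$, $i \in S$, by $y$. For almost all $(s, t)$ the whole integrand is holomorphic in $|y| > 1$, with integrable singularities on $|y| = 1$. For large $\operatorname{Re} \nu$ it vanishes at $y = \infty$. Its mean over $|y| = 1$ is then zero, and so is the residue.
\end{proof}

\subsection{All oscillators}

\begin{proposition} \label{p:trace}
On $\widehat\calF$, the coefficient of $\lambda^n$ in $Q_a(\lambda)$ is
\[
\Tr_M (\calL_r \cdots \calL_1), \qquad \calL_j = {:} \exp \Bigl( \sum_{k \ne 0} \gamma_{j,k} \mathsf A_k / k \Bigr) {:} \, K(p_j).
\]
In particular, it preserves the level.
\end{proposition}

\begin{proof}
By rotation we may take $a = r$. Consider a word with $n$ copies of each letter. Form $\Pi_j$ and $h_i^{(j)}$ by taking the times of the letters $j$ as $\sigma$ and the times of the letters $j - 1$ as $\tau$. Apply the word to the vector with occupation numbers $m_1, \ldots, m_l$. Just before the $i$-th letter $j$, the $j$-th occupation number is $m_j + h_i^{(j)}$. We have
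\[
- b q^N v_m = \kappa_q^{-1} (1 - q^{2m}) v_{m-1}, \qquad b^\dagger q^{-N} v_{m-1} = q^{1-m} v_m,
\]
and these two steps occur equally often. The remaining factor $q^{N_1 + \cdots + N_l}$ in the image of $e_0$ contributes $\prod_i q^{m_1 + \cdots + m_l - h_i^{(r)}}$. So by \eqref{rho} the diagonal matrix element of the word is
\[
(q \kappa_q^{-r})^n \prod_{j=1}^r q^{- \sum_i h_i^{(j)}} \prod_{j=1}^l \prod_i \bigl( 1 - q^{2(m_j + h_i^{(j)})} \bigr).
\]
By \eqref{phase}, the first product turns $\prod_j |\Pi_j|$ into $q^{-rn/2} \prod_j \Pi_j$. The sum over words removes the ordering of the integration variables. Thus the $n$-th term of \eqref{T} is $(q^{1 - r/2} (2\pi / \kappa_q)^r \zeta^s)^n$ times the cyclic integral, with respect to $\mu$, of the $r$ kernels \eqref{kernel} with $\nu = p_r - p_j$, each multiplied by ${:} \exp \sum_i (\Phi_j(s_i) - \Phi_j(t_i)) {:}$. Now we apply Lemma \ref{l:kernel} and the identity $2\pi / (\kappa_q \Gamma(g)) = - \ii \Gamma(1-g)$.

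It remains to identify the cyclic integral with the trace. The eigenvalues of $K(p_j)$ are $O(\prod_i (1 + |m_i|)^{g-1})$, and $r(1-g) > 1$. So the Fock space matrix elements of $\calL_j$ lie in the $r$-th Schatten class. Conjugate them by $|\Delta|^g$ and smooth them on both sides with the Poisson kernel. For the smoothed operators the trace equals the integral. They converge in the Schatten norm. Their kernels converge almost everywhere along a subsequence, and they satisfy \eqref{bound} up to a uniform constant, because the Poisson means of $|1 - t|^{-g}$ are $O(|1 - t|^{-g})$. The cyclic integral of this bound is finite by Young's inequality, as $|1 - t|^{-g} \in L^{r/(r-1)}$. Dominated convergence completes the proof.
\end{proof}

\section{Bethe covectors} \label{s:bethe}

\subsection{Bethe equations}

Consider the equations
\begin{equation} \label{bae}
\frac{P(w_\alpha + g - 1)}{P(w_\alpha)} = \prod_{\beta \ne \alpha} R(w_\alpha - w_\beta), \qquad R(u) = \frac{(u + 1)(u - g)(u + g - 1)}{(u - 1)(u + g)(u - g + 1)},
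\end{equation}
for $w_1, \ldots, w_N$. We call a solution \emph{regular} if $w_\alpha - w_\beta \notin \{0, 1, g, 1 - g\}$ for $\alpha \ne \beta$, and
\begin{equation} \label{nr}
\sum_{\alpha \in S} (w_\alpha - p_a) \notin \bbZ + g \bbZ
\end{equation}
for all $a$ and all nonempty $S \subset \{1, \ldots, N\}$. We put $B(x) = \prod_\alpha (x - w_\alpha)$ and
\begin{gather}
\phi(x) = \frac{B(x + g) B(x + 1 - g)}{B(x) B(x + 1)} \prod_{j=1}^r \frac{\Gamma(x - p_j + g)}{\Gamma(x - p_j + 1)}, \notag \\
\Lambda_a(\lambda) = \sum_{n \ge 0} \lambda^n \sum_{m_1 \ge \cdots \ge m_n \ge 0} \ \prod_{i=1}^n \phi \bigl( p_a + m_i + g(n - i) \bigr). \label{Lambda}
\end{gather}
We have $\phi(p_a + m + gj) = O((1 + m + j)^{-r(1-g)})$. So the sum of the absolute values of the terms in the $n$-th coefficient is at most
\begin{equation} \label{est}
C^n / (n!)^{r(1-g) - 1},
\end{equation}
and $\Lambda_a$ is entire. The rest of this section proves the following statement.

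\begin{proposition} \label{p:bethe}
For every regular solution there is a nonzero linear form $\mathsf b$ on $\widehat\calF_N$ such that $\mathsf b \circ Q_a(\lambda) = \Lambda_a(\lambda) \, \mathsf b$ for all $a$. Its components in the monomial basis are rational functions of $g$, $p_j$ and $w_\alpha$ over $\bbQ$.
\end{proposition}

\subsection{Definition of the covector}

Let $E$ have a basis $\ket S$, $S \subset \{1, \ldots, N\}$. To $S$ we attach the vector $x$ with $x_\beta = w_\beta$ for $\beta \in S$ and $x_\beta = w_\beta - 1$ otherwise. Put $\mathsf e_\alpha \ket S = c_\alpha^+(x) \ket{S \cup \{\alpha\}}$ for $\alpha \notin S$, and $\mathsf e_\alpha \ket S = 0$ for $\alpha \in S$. Then
\[
\mathsf e_\alpha^2 = 0, \qquad \mathsf e_\alpha \mathsf e_\beta = R(w_\alpha - w_\beta) \, \mathsf e_\beta \mathsf e_\alpha,
\]
and the ordered products $\mathsf e_S$ form a basis of the algebra $\calE$ generated by the $\mathsf e_\alpha$. Let $H'$ and $K'(p)$ act on $\ket S$ by $\sum_{\alpha \in S} w_\alpha$ and $\prod_{\alpha \in S} \psi(w_\alpha - p)$. For $k > 0$ define elements of $\calE$ by
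\[
\pi'_1 = \sum_\alpha \mathsf e_\alpha, \qquad k \ell'_k = [H', \pi'_k], \qquad k \pi'_{k+1} = [\ell'_1, \pi'_k],
\]
and put $\mathsf A'_k = \ad \pi'_k$.

The $\pi'_k$ commute, and the primed operators satisfy $[\ell'_k, \pi'_j] = j \pi'_{k+j}$ and \eqref{ward}. Moreover, some polynomial in the $\pi'_k$ maps $\ket\varnothing$ to $\ket{\{1, \ldots, N\}}$. To see this, take Jack polynomials in $N$ variables and an index $m$ with distinct parts. Consider the span of the $\ket{m + m'}$ with all $m'_i \ge 0$, modulo those with some $m'_i \ge 2$. Up to a shift of $H$ and a rescaling of $K(p)$, this is the module $E$ with $w_\alpha = x_\alpha + 1$. The required polynomial is the one expressing $t_1 \cdots t_N$. Such $w$ are Zariski dense, and all the identities are rational in $w$.

Put $K' = K'(p_r) \cdots K'(p_1)$. For $X \in \calE K'$ let $\tr X$ be the coefficient of $\ket{\{1, \ldots, N\}}$ in $X \ket\varnothing$. Conjugation by $K'$ multiplies $\mathsf e_\alpha$ by the left hand side of \eqref{bae}. Therefore the Bethe equations say that
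\begin{equation} \label{cyc}
\tr (Y X) = \tr (X Y), \qquad X \in \calE K', \quad Y \in \calE.
\end{equation}
We define
\[
\mathsf b(v) = \tr \langle 0 | \calL'_r \cdots \calL'_1 \ket v, \qquad \calL'_j = \exp \Bigl( \sum_{k > 0} \gamma_{j,k} \mathsf A'_k / k \Bigr) K'(p_j).
\]

Suppose that $\mathsf b = 0$. Then $\tr$ vanishes on the span $\mathcal N$ of the products $X_r \cdots X_1$, where $X_j$ is a monomial in the $\mathsf A'_k$ applied to $K'(p_j)$. By \eqref{ward},
\[
[\ell'_k, X] \in r (1 - g) k \, \pi'_k X + \mathcal N, \qquad X \in \mathcal N.
\]
If $Y$ is a monomial in the $\pi'_j$ with $d$ factors, then $[\ell'_k, Y]$ is a combination of monomials with $d$ factors. The relation $\tr [\ell'_k, Y X] = 0$ now shows, by induction on $d$, that $\tr (Y X) = 0$ for all such $Y$. But $\tr (Y K') = 1$ for some polynomial $Y$ in the $\pi'_j$. Hence $\mathsf b \ne 0$.

\subsection{Fusion}

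On $M \otimes E$ we put $H_0 = H + H'$, $K_0(p) = K(p) K'(p)$ and, for $k > 0$,
\begin{gather*}
\boldsymbol\pi_k = \pi_k + \pi'_k, \qquad \mathbf H = H_0 + \mathcal U, \qquad \mathcal U = g (1 - g) \sum_{k > 0} k \, \pi_{-k} \pi'_k, \\
\mathbf K(p) = e^\Omega K_0(p), \qquad \Omega = - g \sum_{k > 0} \mathsf A_{-k} \mathsf A'_k / k.
\end{gather*}
Normal ordering gives
\begin{equation} \label{LL}
\langle 0 | \calL'_j \calL_j = \langle 0 | \exp \Bigl( \sum_{k > 0} \gamma_{j,k} \ad \boldsymbol\pi_k / k \Bigr) \mathbf K(p_j).
\end{equation}

\begin{lemma} \label{l:K}
We have $[\mathbf H, \mathbf K(p)] = 0$ and
\begin{equation} \label{ward1}
\mathbf K(p) \bigl( [\mathbf H, \boldsymbol\pi_1] - p \, \boldsymbol\pi_1 \bigr) = \bigl( [\mathbf H, \boldsymbol\pi_1] - (p + 1 - g) \boldsymbol\pi_1 \bigr) \mathbf K(p).
\end{equation}
\end{lemma}

\begin{proof}
It follows from \eqref{ell} that
\begin{multline*}
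e^{-\Omega} (\ad H_0) e^\Omega = \ad H_0 - g \sum_{k > 0} \bigl( \mathsf A_{-k} \ad \ell'_k - \mathsf A'_k \ad \ell_{-k} \bigr) \\
+ \frac{g^2}{2} \sum_{i, j > 0} \bigl( \mathsf A_{-i} \mathsf A_{-j} \mathsf A'_{i+j} + \mathsf A'_i \mathsf A'_j \mathsf A_{-i-j} \bigr).
\end{multline*}
Apply this to $K_0(p)$ and use \eqref{ward} in both factors. The cubic terms cancel, and so do the terms containing $p + (1-g)/2$. The anticommutators add up to $- [\mathcal U, K_0(p)]$. Since $\ad \mathcal U$ commutes with $\Omega$, the first statement follows.

We have $[\mathbf H, \boldsymbol\pi_1] = \ell_1 + \ell'_1$. With $K_0(p)$ in place of $\mathbf K(p)$, equation \eqref{ward1} is the case $k = 1$ of \eqref{ward}. It is preserved by $e^\Omega$, because
\[
[\ad \ell_1, \Omega] = g \sum_{k > 0} \mathsf A_{-k} \mathsf A'_{k+1} = - [\ad \ell'_1, \Omega]. \qedhere
\]
\end{proof}

\begin{lemma} \label{l:J}
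There is an operator $J = 1 + \sum_{S \ne \varnothing} J_S \mathsf e_S$, with $J_S$ bounded on $M$, such that
\[
J^{-1} \mathbf H J = H_0, \qquad J^{-1} \mathbf K(p) J = K_0(p), \qquad J^{-1} \boldsymbol\pi_1 J = \pi_1 + \sum_\alpha \varphi_\alpha \mathsf e_\alpha,
\]
where
\[
\varphi_\alpha \ket m = \prod_i \frac{(x_i + g - w_\alpha)(x_i + 1 - g - w_\alpha)}{(x_i - w_\alpha)(x_i + 1 - w_\alpha)} \ket m.
\]
\end{lemma}

\begin{proof}
We solve $[H_0, J] = - \mathcal U J$ by induction on $|S|$, with $J_S$ removing $|S|$ boxes. Each step divides by $\sum_{\alpha \in S} w_\alpha$ minus a sum of $|S|$ contents. By \eqref{nr} these numbers lie in finitely many nonzero cosets of $\bbZ$. Hence $J_S$ exists and is bounded. The operator $J^{-1} \mathbf K(p) J$ commutes with $H_0$. It equals $K_0(p)$ plus terms $Y_S \mathsf e_S K'(p)$, where $S \ne \varnothing$ and $Y_S$ removes $|S|$ boxes. These terms vanish by \eqref{nr}.

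Write $J^{-1} \boldsymbol\pi_1 J = \pi_1 + \sum_{S \ne \varnothing} X_S \mathsf e_S$. Suppose that $X_S$ has a nonzero matrix element whose net effect is to add boxes of contents $c$ and to remove boxes of contents $c'$. Since $g$ is irrational, no $c$ equals a $c'$. Equation \eqref{ward1} gives, identically in $p$,
\[
\prod_{\alpha \in S} \psi(w_\alpha - p) \prod \psi(c - p) \Big/ \prod \psi(c' - p) = \psi \Bigl( \sum_{\alpha \in S} w_\alpha + \sum c - \sum c' - p \Bigr).
\]
Comparing zeros and poles, we see that the divisor $\sum [w_\alpha] + \sum [c] - \sum [c']$ is a single point. No $w_\alpha$ is a content. So $|S| = 1$ and $X_S$ is diagonal.

Finally, $X_{\{\alpha\}} = 1 + [\pi_1, J_{\{\alpha\}}]$ has the diagonal elements
\[
1 - g (1 - g) \sum_i \biggl( \frac{c_i^-(x) \, c_i^+(x - \epsilon_i)}{w_\alpha - x_i} - \frac{c_i^+(x) \, c_i^-(x + \epsilon_i)}{w_\alpha - x_i - 1} \biggr).
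\]
This is the partial fraction expansion of the eigenvalue of $\varphi_\alpha$ in the variable $w_\alpha$.
\end{proof}

\subsection{Eigenvalues}

By Proposition \ref{p:trace}, the coefficient of $\lambda^n$ in $\mathsf b(Q_a(\lambda) v)$ is
\[
(\Tr_M \otimes \tr)(X), \qquad X = \langle 0 | \calL'_r \calL_r \cdots \calL'_1 \calL_1 \ket v.
\]
The operator $X$ is of trace class, so by \eqref{cyc} we may replace it with $J^{-1} X J$. By \eqref{LL}, $X$ is built from the $\boldsymbol\pi_k$ and the $\mathbf K(p_j)$ exactly as $\langle 0 | \calL'_r \cdots \calL'_1 \ket v$ is built from the $\pi'_k$ and the $K'(p_j)$. Also, $k \boldsymbol\pi_{k+1} = [[\mathbf H, \boldsymbol\pi_1], \boldsymbol\pi_k]$.

By Lemma \ref{l:J}, none of the conjugated operators removes boxes. Hence the term $\pi_1$ of $J^{-1} \boldsymbol\pi_1 J$ does not contribute to the trace. What is left is the expression defining $\mathsf b(v)$, with $\mathsf e_\alpha$ replaced by $\varphi_\alpha \mathsf e_\alpha$ and $K'(p_j)$ by $K_0(p_j)$. The result is
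\[
\Tr_M \bigl( \varphi_1 \cdots \varphi_N \, K(p_r) \cdots K(p_1) \bigr) \, \mathsf b(v).
\]
Since $K(p_a) \ket m = 0$ for $m_n < 0$, this trace is the $n$-th coefficient of \eqref{Lambda}. Proposition \ref{p:bethe} is proved.

\section{Bethe equations versus opers} \label{s:oper}

\subsection{Admissible polynomials}

For any monic polynomial $B$ with roots $w_1, \ldots, w_N$ put
\begin{equation} \label{U}
U(x) = P(x) \frac{B(x + 1) B(x - g)}{B(x) B(x + 1 - g)} = P(x) \prod_\alpha \Bigl( 1 - \frac{g}{(x - w_\alpha)(x - w_\alpha + 1 - g)} \Bigr).
\end{equation}
We call $B$ \emph{admissible} if there are a rational function $f(z, x)$ and a differential operator $L$ in $z$ with rational coefficients, such that $B f$ is polynomial in $x$, $f(z, \infty) = f(\infty, x) = 1$, and
\begin{equation} \label{key}
L \bigl( z^x f(z, x) \bigr) = z^x \bigl( U(x) f(z, x - g) - z f(z, x + 1 - g) \bigr).
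\end{equation}
Expand $f = \sum_{k \ge 0} f_k(x) z^{-k}$, with $f_0 = 1$, and $L = - z + \sum_{k \ge 0} z^{-k} L_k(D)$. Then
\begin{equation} \label{rec}
f_{k+1}(x + 1 - g) - f_{k+1}(x) + L_k(x) = U(x) f_k(x - g) - \sum_{j < k} L_j(x - k + j) f_{k-j}(x).
\end{equation}
Here $L_k$ is the polynomial part of the right hand side, and the remainder determines $f_{k+1}$. Thus \emph{$B$ determines $L$ and $f$}. Moreover, the coefficients of $L_k - \delta_{k0} P$, and those of $f_{k+1}$ at $x = \infty$, are given by universal polynomials in $g$, $(1-g)^{-1}$ and the coefficients of $P$ and $B$. These polynomials are divisible by $g$.

\subsection{From opers to polynomials}

\begin{proposition} \label{p:adm}
Every oper comes from an admissible polynomial. Its exponents at any point of $\bbC^\times$ are integers, distinct modulo $r$, with sum $r(r-1)/2$.
\end{proposition}

\begin{proof}
Fix a singular point $z_k \in \bbC^\times$ and put $t = z / z_k - 1$. The singularity is regular, and its exponents $n_1, \ldots, n_r$ are distinct integers independent of $\lambda$. Their sum is $r(r-1)/2$, because the Wronskian of \eqref{ode} is a multiple of a power of $z$. The Frobenius recursion gives solutions $t^{n_i} + \cdots$ whose coefficients are polynomials in $\lambda$. Let $V_k \subset \bbC((t))$ be the closure of the span of their Taylor coefficients in $\lambda$.

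The operator $z^{-g} L$ maps this span onto itself, and the span contains its kernel. Let $\mathcal S$ be the set of orders of the nonzero elements of $V_k$. It is bounded below, and subtraction of $r$ is a bijection from $\mathcal S \smallsetminus \{n_1, \ldots, n_r\}$ onto $\mathcal S$. So $\mathcal S$ is the disjoint union of the progressions $n_i + r \bbZ_{\ge 0}$, and the $n_i$ are distinct modulo $r$. In view of their sum, for large $d$ we have
\[
t^d \bbC[[t]] \subset V_k \subset t^{-d} \bbC[[t]], \qquad \dim t^{-d} \bbC[[t]] / V_k = d.
\]

We look for $f$ rational in $z$, equal to $1$ at $\infty$, with poles of order at most $d$ at the $z_k$ and no other poles, such that $z^x f \in V_k$ for all $k$. Write its polar part at $z_k$ as $\sum_{j=1}^d c_j (x t)^{-j}$. As $x \to \infty$, the rescaled linear conditions for different $k$ decouple and tend to
\[
\frac{1}{m!} + \sum_{j=1}^d \frac{c_j}{(m + j)!} = 0, \qquad -d \le m < d, \quad m \notin \mathcal S.
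\]
This system is nondegenerate, since $(m + d)! / (m + j)!$ is a polynomial in $m$ of degree $d - j$. Hence for large $x$ the function $f$ exists, is unique, and equals $1 + O(1/x)$.

Let $\Theta(z) = \prod_k (z - z_k)^d$ have degree $n$. Let $v(x)$ be the class of $z^x / \Theta(z)$ in the $n$-dimensional space $\bigoplus_k t^{-d} \bbC[[t]] / V_k$. Then
\[
\det \bigl( v(x), \ldots, v(x + n - 1) \bigr) = \mathrm{const} \cdot B(x) \prod_k z_k^{d x}
\]
with a nonzero constant and a monic polynomial $B$. Cramer's rule for the coefficients of $\Theta f$ shows that $B f$ is polynomial in $x$ and that
\begin{equation} \label{f0}
f(0, x) = B(x + 1) / B(x).
\end{equation}
So the difference of the two sides of \eqref{key} is $z^{x+1} h$, where $h$ vanishes at $z = \infty$ and has poles only at the $z_k$. Since $z^{x + 1 - g} h \in V_k$ for all $k$, uniqueness gives $h = 0$.
\end{proof}

\subsection{From Bethe roots to opers}

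For a regular solution of \eqref{bae} put
\begin{equation} \label{Z}
c_\alpha = - \operatorname{Res}_{w_\alpha} U, \qquad Z_{\beta\alpha} = \frac{c_\alpha}{w_\alpha - w_\beta - 1}, \qquad \tau(z) = \det (z - Z).
\end{equation}
The $c_\alpha$ are nonzero, so $\tau(0) \ne 0$ by the Cauchy determinant.

\begin{proposition} \label{p:oper}
The polynomial $B$ of a regular solution is admissible. The corresponding $L$ is an oper, and $A_a = \Lambda_a$ for all $a$. The singular points of $L$ in $\bbC^\times$ are the zeros of $\tau$. At a simple zero the exponents are \eqref{exp}.
\end{proposition}

\begin{proof}
Equations \eqref{bae} say that the residue of $U$ at $w_\alpha + g - 1$ is $c_\alpha$. Let $\mathcal W$ be the space of functions
\[
y(x) = z^x \Bigl( h(x) + \sum_\alpha \frac{\rho_\alpha}{x - w_\alpha} \Bigr), \qquad h \in \bbC(z)[x], \quad \rho_\alpha \in \bbC(z),
\]
such that $\operatorname{Res}_{w_\alpha} y = c_\alpha \, y(w_\alpha - 1)$. These conditions read $(\rho (z - Z))_\alpha = c_\alpha h(w_\alpha - 1)$, so each $h$ determines a unique $y$. Let $y = z^x f$ correspond to $h = 1$. The space $\mathcal W$ is stable under $D$, and $D$ raises the degree of $h$ by one. Hence $\mathcal W = \bbC(z)[D] \, y$.

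Consider $\tilde y(x) = U(x) y(x - g) - y(x + 1 - g)$. The poles at $w_\alpha + g$ are cancelled by zeros of $U$. The residue at $w_\alpha + g - 1$ is $c_\alpha y(w_\alpha - 1) - \operatorname{Res}_{w_\alpha} y = 0$. Finally, since $U(w_\alpha - 1) = 0$,
\[
\operatorname{Res}_{w_\alpha} \tilde y = - c_\alpha \, y(w_\alpha - g) = c_\alpha \, \tilde y(w_\alpha - 1).
\]
Thus $z^g \tilde y \in \mathcal W$, which is \eqref{key}. The coefficients of $L$ lie in $\bbC[z, \tau^{-1}]$. At $z = 0$ the conditions say that $f(0, w_\alpha - 1) = 0$. So \eqref{f0} holds, and $L$ equals $P(D)$ at $z = 0$.

With $W = \operatorname{diag}(w_\alpha)$, every row of $Z W - W Z - Z$ is $(c_1, \ldots, c_N)$. Therefore $\sum_\alpha \rho_\alpha = - \Tr Z (z - Z)^{-1}$, that is,
\begin{equation} \label{f1}
f = 1 + (N - D \log \tau) / x + O(x^{-2}).
\end{equation}
The three highest powers of $x$ in \eqref{key}, together with \eqref{rec}, show that $L$ has the form \eqref{L} with
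\begin{equation} \label{ur}
u_{r-2} = (r D^2 - g D) \log \tau.
\end{equation}

Now we solve \eqref{ode}. Put $x_{mn} = p_a + m + g n$. By \eqref{key}, the series $\Psi = \sum_{m, n \ge 0} \lambda^n C_{mn} \, y(x_{mn})$ is a solution if
\[
U(x_{mn}) \, C_{mn} = C_{m-1, n} + C_{m, n-1}.
\]
The function
\[
F(x) = \frac{B(x + 1 - g)}{B(x + 1) \prod_j \Gamma(x - p_j + 1)}
\]
satisfies $U(x) F(x) = F(x - 1)$, $F(p_a - 1) = 0$ and $F(x) = \phi(x) F(x + g - 1)$. So we can take $C_{mn} = F(x_{mn}) \Sigma_{mn}$, where $\Sigma_{m0} = 1$ and, for $n > 0$,
\[
\Sigma_{mn} - \Sigma_{m-1, n} = \phi(x_{m, n-1}) \, \Sigma_{m, n-1}, \qquad \Sigma_{-1, n} = 0.
\]
This means that $\Sigma_{mn}$ is the $n$-th coefficient of \eqref{Lambda}, with the sum restricted to $m_1 \le m$. By \eqref{est}, the series $\tau \Psi$ converges to an entire function of $\lambda$ and $\log z$. Its leading coefficient is nonzero, so $\Psi$ is a constant multiple of $\Psi_a$. The $\Psi_a$ form a basis of solutions. Hence $L$ is an oper.

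By Stirling's formula and Laplace's method, as $z \to +\infty$,
\[
\sum_m F(x_{mn}) z^{x_{mn}} \sim G(z) = c \, z^{c'} \exp (r z^{1/r}),
\]
where $c \ne 0$ and $c'$ do not depend on $n$. The sum of the absolute values of the terms is $O(|G|)$ uniformly in $n$, and each single term is $o(G)$. Also $f(z, x_{mn}) \to 1$ uniformly in $m$ and $n$. Using \eqref{est} to sum over $n$, we get $\Psi / G \to \Lambda_a(\lambda)$. Since $\Lambda_a(0) = 1$, this proves that $A_a = \Lambda_a$.

By \eqref{ur}, every zero of $\tau$ is singular. At a simple zero all solutions have at most simple poles, and \eqref{ur} shows that the sum of the squares of the exponents is $\sum_{i<r} i^2 + 2r$. By Proposition \ref{p:adm}, the exponents are then $-1, 0, \ldots, r - 2$ with one number $j \ge 0$ replaced by $j + r$. The sum of their squares is $\sum_{i<r} i^2 + 2r(j + 1)$, so $j = 0$.
\end{proof}

\section{Classification of opers} \label{s:count}

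Admissibility and regularity are preserved by isomorphisms of fields. Any two generic sets of parameters are related by an automorphism of $\bbC$. Likewise, $\bbC$ is isomorphic to the field of Puiseux series over $\bbC$ in such a way that $g$ becomes the variable and the $p_j$ remain constants. So we may count solutions in the limit $g \to 0$.

\subsection{Strings}

A \emph{string} of length $k \ge 1$ is a pair $(k, y)$ with $P(y + k) = P(y)$. Its points are $y + 1, \ldots, y + k$.

\begin{lemma} \label{l:str}
\leavevmode
\begin{enumerate}
\item There are $l$ strings of each length $k$, and $P'(y + k) \ne P'(y)$ for each of them.
\item For any nonempty finite family of strings, repetitions allowed, $\sum (y - p_a) \notin \bbZ$.
\item If $(k, y)$ is a string and $P(y + i) = P(y + j)$ with integers $i < j$, then $(i, j) = (0, k)$. In particular, different strings lie in different cosets of $\bbZ$.
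\item For fixed $a$, the numbers $k (p_a - y)^{-1} (p_a - y - k)^{-1}$ are linearly independent over $\bbQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $P(x + k) - P(x)$ has degree one in $p_1$, with coprime coefficients. So it is irreducible in $\bbC[x, p_1, \ldots, p_r]$, which gives (1).

Algebraic relations over $\bbQ$ persist under analytic continuation in the $p_j$. Make the $p_j$ real and distinct, with $p_a$ the largest, and scale them to infinity. After rescaling, each $y$ tends to a critical point of $P$, so $\operatorname{Re} (y - p_a) \to -\infty$. This gives (2). By irreducibility, a given string $(k, y)$ can be continued to $y = p_a$ at a general point of a hyperplane $p_j = p_a + k$. There its number in (4) has a pole, while those of all other strings stay finite. This gives (4).

The coefficients of $P(y + x)$ generate a field of transcendence degree at least $r - 1$. The equalities $P(y) = P(y + k)$ and $P(y + i) = P(y + j)$ are affine relations over $\bbQ$ between these coefficients, so they must be proportional. Hence $(j^m - i^m)/(j - i) = k^{m-1}$ for $m \le r$. As $r \ge 3$, we get $i + j = k$ and $ij = 0$.
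\end{proof}

A \emph{configuration} of size $N$ is a multiset of strings of total length $N$. By (1), there are $\dim \calF_N$ of them.

\subsection{Existence}

\begin{lemma} \label{l:ex}
For each configuration there is a regular solution of \eqref{bae}, algebraic in $g$, which tends to the points of its strings as $g \to 0$.
\end{lemma}

\begin{proof}
Put $g = \eta^2$. For each copy $\mu$ of a string $(k, y)$ in the configuration write
\[
w_{\mu j} = y + j + \eta \xi_\mu + \eta^2 (\delta_{\mu 1} + \cdots + \delta_{\mu, j-1}), \qquad j = 1, \ldots, k.
\]
We have
\begin{gather*}
R(-1 - \eta^2 \delta) = \delta / (\delta + 1) + O(\eta^2), \\
R(\eta \xi) = 1 - 2 \eta / \xi + O(\eta^2), \qquad R(\pm 1 + \eta \xi) = 1 + \eta / \xi + O(\eta^2),
\end{gather*}
and $R(u) = 1 + O(\eta^2)$ away from $0$ and $\pm 1$. Replace the $k$ equations of the copy $\mu$ by the products of the first $j$ of them, $j < k$, and by $\eta^{-1}$ times the logarithm of the product of all of them. The new equations are holomorphic at $\eta = 0$, where they become
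\[
\frac{\delta_{\mu j}}{\delta_{\mu j} + 1} = \frac{P(y)}{P(y + j)}, \qquad \frac{P'(y + k) - P'(y)}{P(y)} \, \xi_\mu = \sum_{\mu' \ne \mu} \frac{2}{\xi_\mu - \xi_{\mu'}}.
\]
Here $\mu'$ runs over the other copies of the same string. By Lemma \ref{l:str}, the first equations have a unique solution, and $\delta_{\mu j} \ne 0, -1$. The second ones are solved by the rescaled zeros of a Hermite polynomial, and their Jacobian there is proportional to a strictly diagonally dominant matrix. The implicit function theorem gives a solution holomorphic in $\eta$. Being nondegenerate, it is algebraic over $\bbQ(g, p_1, \ldots, p_r)$. Its form and Lemma \ref{l:str} show that it is regular.
\end{proof}

\subsection{Uniqueness}

We use valuations $v$ which are trivial on $\bbQ$, and we call an element integral if its valuation is nonnegative.

\begin{lemma} \label{l:int}
Suppose that $g$ and the coefficients of $P(x) - P(0)$ are integral. Then each root $w$ of an admissible polynomial satisfies $v(w) \ge 0$ or $r v(w) > v(P(0))$.
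\end{lemma}

\begin{proof}
Suppose that a root $w$ of least valuation satisfies neither inequality. By \eqref{rec} with $k = 0$, the residues of $U$ at the points $x$ with $v(x / w - 1) > 0$ add up to zero. Put $x = w \xi$. By \eqref{U}, the function $g^{-1} w^{2-r} (U - P)$ reduces to $- (\xi^r + c) \sum_\alpha (\xi - \xi_\alpha)^{-2}$, where $c$ is a constant and $\xi_\alpha$ is the reduction of $w_\alpha / w$. Its residue at $\xi = 1$ is nonzero, which is a contradiction.
\end{proof}

Put $\nabla h(x) = h(x + 1) - h(x)$, and let $\equiv$ denote equality modulo polynomials.

\begin{lemma} \label{l:lin}
Let $G, h_1, h_2, \ldots$ be rational functions such that $G(\infty) = 0$ and
\begin{equation} \label{lin}
\nabla h_1 \equiv P \, \nabla G, \qquad \nabla h_{k+1}(x) \equiv \bigl( P(x) - P(x - k) \bigr) h_k(x).
\end{equation}
Then $G$ is a linear combination of the functions $\sum_{j=1}^k (x - y - j)^{-1}$, where $(k, y)$ are strings.
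\end{lemma}

\begin{proof}
Let $\sim$ denote equality modulo $\nabla \bbC(x)$, which contains all polynomials. For a polynomial $F$ let $F_k(x)$ be its divided difference at the points $P(x), P(x - 1), \ldots, P(x - k)$. Then
\begin{multline*}
F_k \nabla h_{k+1} \sim - \bigl( F_k(x) - F_k(x - 1) \bigr) h_{k+1} \\
= - F_{k+1} \bigl( P(x) - P(x - k - 1) \bigr) h_{k+1} \sim - F_{k+1} \nabla h_{k+2}.
\end{multline*}
Since $F_k = 0$ for large $k$, the function $h = P \, \nabla G$ satisfies $F(P) \, h \sim 0$. So the polar parts of $F(P) \, h$ in one coset of $\bbZ$, translated to a common point, add up to zero. We can prescribe the jets of $F$ at finitely many points. Hence the same is true for the points of the coset at which $P$ has one given value.

By Lemma \ref{l:str}, $h$ can therefore have poles only at $y$ and $y + k$ for strings $(k, y)$. Both $h(x) + h(x + k)$ and $P(x) h(x) + P(x + k) h(x + k)$ are regular at $y$. As $P'(y) \ne P'(y + k)$, the poles are simple, with opposite residues. The same holds for $\nabla G$, apart from possible poles at the $p_a$. Such a pole would be the only pole of $\nabla G$ in its coset, which is impossible for a difference.
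\end{proof}

\begin{proposition} \label{p:count}
The admissible polynomials of degree $N$ are exactly the $\dim \calF_N$ polynomials given by Lemma \ref{l:ex}.
\end{proposition}

\begin{proof}
These polynomials are admissible by Proposition \ref{p:oper}. Let $B$ be any admissible polynomial over the field of Puiseux series in $g$. By Lemma \ref{l:int} it has a reduction $B_0$ at $g = 0$. Divide \eqref{rec} by $g$ and reduce. The divisibility noted after \eqref{rec} removes the nonlinear terms. We obtain \eqref{lin}, with $G = B_0' / B_0$ and with $h_k$ the reduction of $f_k / g$. By Lemmas \ref{l:lin} and \ref{l:str}, the roots of $B_0$ are the points of a configuration.

Suppose that $\tilde B \ne B$ is admissible and has the same reduction. Choose $\varepsilon$ so that $(\tilde B - B) / \varepsilon$ has a nonzero reduction $B_1$. Then $\deg B_1 < N$. The coefficients of $f_k / g$ are polynomials in those of $B$, with integral coefficients. Hence $(\tilde f_k - f_k) / (g \varepsilon)$ has a reduction $h_k$, a rational function with denominator $B_0^2$. Subtract the two recursions \eqref{rec}, divide by $g \varepsilon$ and reduce. The nonlinear terms again carry an extra factor $g$, and we obtain \eqref{lin} with $G = (B_1 / B_0)'$. This function has no residues, so it vanishes by Lemma \ref{l:lin}. Then $B_1 = 0$, a contradiction.
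\end{proof}

\subsection{Singular points}

\begin{proposition} \label{p:simple}
For every regular solution the zeros of $\tau$ are simple.
\end{proposition}

\begin{proof}
We regard a zero $z_0$ as an algebraic function of $P(0)$, over the field generated by $g$ and the other coefficients of $P$. We show that $z_0$ vanishes at a finite value of $P(0)$, and that all zeros of $\tau$ vanishing there are simple.

\emph{Step 1.} Give weight $1$ to $x$ and the $w_\alpha$, and weight $r$ to $P(0)$. By \eqref{rec}, $f_k$ has weight at most $rk - 1$ for $k \ge 1$. Omit the terms of lower weight and those containing some $w_\alpha$. The recursion becomes
\[
(1 - g) f_1' \equiv - g N P(0) / x^2, \qquad (1 - g) f_{k+1}' \equiv - g (x^r + P(0)) f_k' + k r x^{r-1} f_k,
\]
with the solution $f_k = - N (g P(0) / (g - 1))^k / x$. By Lemma \ref{l:int}, the omitted terms are of smaller order at any place over $P(0) = \infty$. By \eqref{f1}, the coefficient of $1/x$ in $f_k$ is $- \Tr Z^k$. So all zeros of $\tau$ are asymptotic to $g P(0) / (g - 1)$. Thus $z_0$ is nonconstant, and it vanishes at some place over a finite value of $P(0)$.

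\emph{Step 2.} Expand everything at this place in Puiseux series in a parameter $\varepsilon$. By Lemma \ref{l:int}, the $w_\alpha$ are integral. For a rational $\sigma > 0$ substitute $\varepsilon^\sigma z$ for $z$, and mark leading coefficients in $\varepsilon$ by a bar. A nonzero differential operator cannot annihilate $z^x \bar f$ for all $x$. So \eqref{key} shows that $L$ has order zero in $\varepsilon$ and that
\begin{equation} \label{bub}
\bar L \bigl( z^x \bar f(z, x) \bigr) = z^x \bar U(x) \bar f(z, x - g).
\end{equation}
If $\bar f \sim x^{-e} F(z)$ at $x = \infty$, the subleading terms give $r D F = g e F$. Since $F$ is rational and $g$ is irrational, $e = 0$. Hence $f$ has order zero in $\varepsilon$, and \eqref{f1} holds for $\bar f$ and $\bar\tau$. The same argument applies to the leading terms of $\bar f$ and $\bar L$ at $z = 0$ and at $z = \infty$. It shows that they are of order $z^0$.

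Let $\bar L$ equal $P_\sigma(D)$ at $z = 0$. The function $h = \bar f(z, x) / \bar f(0, x) = 1 + \sum_{k > 0} h_k(x) z^k$ satisfies
\begin{equation} \label{bub2}
\bar L (z^x h(z, x)) = z^x P_\sigma(x) \, h(z, x - g), \qquad h(z, \infty) = 1.
\end{equation}
At order $z^k$ this equation determines $h_k$ and the $k$-th coefficient of $\bar L$, up to a solution of
\[
P_\sigma(x + k) h_k(x) \equiv P_\sigma(x) h_k(x - g), \qquad h_k(\infty) = 0.
\]
Let $x_0$ and $x_0 + (n - 1) g$ be the first and the last pole of a nonzero solution in a coset of $g \bbZ$. Then
\begin{equation} \label{res}
P_\sigma(x_0 + k) = P_\sigma(x_0 + n g) = 0, \qquad k, n \ge 1.
\end{equation}

\emph{Step 3.} Let $\sigma$ be the largest valuation of a zero of $\tau$. Then $P_\sigma = \bar P$, because the $u_j$ vanish at $0$ and have no poles of larger valuation. By \eqref{f1} we have $h \ne 1$, so a relation \eqref{res} holds. The roots of $\bar P$ have transcendence degree $r - 1$ over $\bbQ(g)$. Hence there is only one such relation, and $g$, $x_0$ and the other $r - 2$ roots are algebraically independent. The pole at $x_0$ is simple, and its residue determines the homogeneous solution. It follows that a solution $h \ne 1$ of \eqref{bub2} is unique up to rescaling of $z$.

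We construct this solution. Put $P_0(x) = \bar P(x) (x - x_0) / (x - x_0 - n g)$. The span of the functions
\[
z^{x_0 + i g} (1 + C_i z^k), \quad 0 \le i < n, \qquad C_0 = 1, \quad \frac{C_i}{C_{i-1}} = \frac{P_0(x_0 + i g)}{P_0(x_0 + k + i g)},
\]
is stable under $z^{-g} P_0(D)$. Let $\mathcal D = D^n + \cdots$ have this span as its kernel. Then $\mathcal D z^{-g} P_0(D) = z^{-g} \bar L \mathcal D$ for a differential operator $\bar L$, and $h = z^{-x} \mathcal D z^x / \prod_{i<n} (x - x_0 - i g)$ solves \eqref{bub2}. By \eqref{f1}, the nonzero roots of $\bar\tau$ are, up to rescaling, those of the normalized Wronskian
\[
\sum_{S \subset \{0, \ldots, n-1\}} z^{k |S|} \prod_{i \in S} C_i \prod_{i \in S, \, j \notin S} \Bigl( 1 + \frac{k}{(i - j) g} \Bigr).
\]
Let $g \to 0$ with $P_0$ fixed. Then $C_i \to C^i$, where $C = P_0'(x_0) / P_0'(x_0 + k)$ is transcendental, as $r \ge 3$. The coefficient of $z^{kj}$ has exact order $g^{-j(n-j)}$, because only one subset $S$ gives the lowest power of $C$. The Newton polygon in $z^k$ is strictly convex, so the roots are simple.

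Finally, at $z = \infty$ the operator $\bar L$ has the exponents $x_0$ and $x_0 + k + n g$ in place of the two in \eqref{res}. If $\tau$ had zeros of a smaller positive valuation, the largest such valuation $\sigma'$ would give a polynomial $P_{\sigma'}$ with these roots. Indeed, both sets of exponents are computed from the constant terms of the Laurent series of the $u_j$ in the annulus between the two scales. But these roots admit no relation \eqref{res}. So $z_0$ has valuation $\sigma$, and it is simple.
\end{proof}

\section{Proof of the theorem} \label{s:proof}

\subsection{Oscillator representations}

Fix $N$ and $a$, and consider the solutions of Lemma \ref{l:ex} with at most $N$ roots. The coefficient of $\lambda$ in $\Lambda_a$ is $\sum_{m \ge 0} \phi(p_a + m)$. Subtract its value for $B = 1$ and let $g \to 0$. The factor of $\phi$ which depends on $B$ is
\[
\prod_\alpha \Bigl( 1 + \frac{g (1 - g)}{(x - w_\alpha)(x - w_\alpha + 1)} \Bigr).
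\]
Only the term $m = 0$, which contains $\Gamma(g)$, survives. The limit is
\[
\frac{1}{P'(p_a)} \sum_{(k, y)} \frac{k}{(p_a - y)(p_a - y - k)},
\]
where the sum is over the configuration. By Lemma \ref{l:str} these limits are distinct. So we can choose generic parameters, with $g$ small, for which the coefficients of $\lambda$ are distinct.

The $Q$-operators commute with the modes of $\sum_j \Phi_j$. Hence $\widehat\calF_N$ is the direct sum of $\calF_N$ and of invariant subspaces isomorphic to $\calF_{N'}$ with $N' < N$. We claim that the forms $\mathsf b$ with $N$ roots restrict to a basis of $\calF_N^*$. By induction, all eigenvalues on the other summands belong to solutions with fewer roots. So the forms $\mathsf b$ vanish on these summands. Their restrictions to $\calF_N$ are then $\dim \calF_N$ nonzero eigencovectors with distinct eigenvalues, which proves the claim.

By Proposition \ref{p:bethe} the claim is an algebraic statement. So it holds for all generic parameters. The same is true for the statement that different admissible polynomials give different operators $L$, which follows for the chosen parameters from $A_a = \Lambda_a$. Propositions \ref{p:adm}, \ref{p:oper}, \ref{p:count} and \ref{p:simple} now give part (1). The basis $v_L$ dual to the forms $\mathsf b$ gives the first statement of part (2).

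Consider the coefficient of $\lambda$ in $Q_a(\lambda)$ on $\calF_0 \oplus \cdots \oplus \calF_N$. The discriminant of its characteristic polynomial is real analytic in the parameters, away from the poles of the traces. It is not identically zero, so it vanishes only on a set of measure zero. Taking all $N$ gives part (3).

\subsection{Prefundamental representations}

We use three known facts. The $q$-character map is an injective ring homomorphism on the Grothendieck ring of the category $\mathcal O$ \cite{HJ, FH15}. The $q$-character of $L^+_{i, c}$, divided by its character, is its highest $\ell$-weight \cite[Theorem 4.1]{FH15}, which we denote by $X_i(c)$. Polynomial relations between the classes of modules, divided by their characters, give the same relations between the operators \eqref{T}, see \cite{BLZ99, BHK, FH18}.

Put $X_0 = X_r = 1$, and record the weight $-\alpha_i$ as $\omega_{i+1} / \omega_i$. The $\ell$-weights found in \cite[section 4.1]{BGKNR} show that the $q$-character of $(\theta_a)_\zeta$, up to a factor independent of $c = \zeta^s$, is
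\begin{gather*}
y_a(c) = X_l(q c) \sum_{M_a \ge \cdots \ge M_l \ge 0} \ \prod_{i=a}^l \varrho_i(M_i), \\
\varrho_i(M) = \Bigl( \frac{\omega_{i+1}}{\omega_i} \Bigr)^M \frac{X_{i-1}(q^{i - l - 2M} c) \, X_{i+1}(q^{i - l - 2M} c)}{X_i(q^{i - l - 2M - 1} c) \, X_i(q^{i - l - 2M + 1} c)}.
\end{gather*}
In the notation of that paper, $M_i = m_{i-a+1} + \cdots + m_{l-a+1}$. It follows that $\omega_a^{-n} y_a(q^{-2n} c)$ is $\omega_r^{-n} X_l(q^{1-2n} c)$ times the same sum restricted to $M_l \ge n$. Taking the difference of this sum in $n$ produces the factor $\varrho_l(n)$ and removes one summation. Repeating this, we find that the determinant of $\omega_a^{-n} y_a(q^{-2n} c)$, with $r - k < a \le r$ and $0 \le n < k$, is
\[
\pm \prod_{n < k} \omega_r^{-n} X_l(q^{1-2n} c) \prod_{j=1}^{k-1} \prod_{n < k - j} \varrho_{r-j}(n).
\]
The product telescopes to $X_{r-k}(q^{2-k} c)$ times a monomial in the $\omega_j$. We replace $c$ by $q^{k-1} \zeta^s$ and normalize. The transfer operator of $L^+_{r-k, \, q \zeta^s}$ is therefore
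\[
\frac{\det \bigl( \omega_a^{-n} Q_a(q^{k - 1 - 2n} \lambda) \bigr)}{\det ( \omega_a^{-n} )}, \qquad r - k < a \le r, \quad 0 \le n < k.
\]
Comparison with \eqref{A} completes the proof of Theorem \ref{t:main}.

\section{Conclusion}

For $l \ge 2$ and generic parameters we have identified three sets: a joint eigenbasis of the $Q$-operators at level $N$, the regular solutions of \eqref{bae} with $N$ roots up to permutation, and the opers with $N$ apparent singularities. The identifications are explicit. Given the Bethe roots, the eigencovector is the form $\mathsf b$, the oper is defined by \eqref{key}, and its singular points are the eigenvalues of the Cauchy matrix \eqref{Z}. The eigenvalue of $Q_a(\lambda)$ and the spectral determinant $A_a(\lambda)$ are both equal to the series \eqref{Lambda}. In particular, on each level the $Q$-operators are diagonalizable and are entire functions of $\lambda$.

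Our argument has the following limits. The assumption $l \ge 2$ is used in section \ref{s:count}, where it keeps different strings apart. At non-generic parameters the eigenvalues are limits of those found here, whenever the $Q$-operators are defined, but singular points may collide or move to $z = 0$. For $l/(l+1) \le g < 1$ the integrals \eqref{T} require analytic continuation and the limit \eqref{A} requires renormalization, and we have not treated this range. It would also be interesting to find an analogue of Proposition \ref{p:trace} for the other simple Lie algebras.

\end{document}
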